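# Automorphy lifting with no residual hypothesis, and the automorphy of Kloosterman motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a minimal automorphy lifting theorem for polarized $p$-adic Galois representations that places no condition on the common residual representation, which may even be trivial. The theorem holds in every dimension, in every regular weight and at every prime $p$. We deduce that, for every odd prime $k$, the motive attached to the $k$-th symmetric power moments of Kloosterman sums is cuspidal automorphic over $\mathbb Q$. In particular its $L$-function is entire.

## 1. Introduction

### 1.1. The problem

For $a\in\mathbb F_q^\times$, write $\sum_{x\neq0}\psi(x+a/x)=-(\alpha_a+\beta_a)$ with $\alpha_a\beta_a=q$, and put
$$\mathsf m_k(q)=\sum_a\sum_{i=0}^k\alpha_a^i\beta_a^{k-i}.$$
Yun [Y] attached Galois representations to these moments. Fresán, Sabbah and Yu [FSY] realized them in a motive $M_k$ over $\mathbb Q$ whose Hodge numbers are at most $1$. They deduced from [PT] that $M_k$ is *potentially* automorphic. Its completed $L$-function $\Lambda_k(s)$ is therefore meromorphic, and for odd $k$ it satisfies the exact functional equation conjectured by Broadhurst and Roberts.

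Potential automorphy does not show that $M_k$ is automorphic over $\mathbb Q$, or that $\Lambda_k$ has no poles. These statements were known only for $k\le 8$ [FSY, §1.1]. There is one prime at which $M_k$ is visibly residually automorphic, namely $2$. There, however, the semisimplified residual representation is trivial, and the known lifting theorems in dimension greater than $2$ do not apply. We prove a general theorem that does.

### 1.2. Results

Fix a prime $p$ and an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$. Global Galois representations are continuous and unramified at almost all places. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$. A representation is *strongly irreducible* if it is irreducible on every open subgroup.

Let $F$ be an imaginary CM field and $c\in G_{F^+}$ a complex conjugation. Let $\mu$ be a character of $G_{F^+}$ with value $-1$ on every complex conjugation. We call $\rho:G_F\to \mathrm{GL}_n(\overline{\mathbb Q}_p)$ *polarized with multiplier $\mu$* if it carries a perfect symmetric pairing with
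$$\langle\rho(g)u,\rho(cgc)u'\rangle=\mu(g)\langle u,u'\rangle .$$
Over a totally real field, *polarized* means orthogonal with totally even multiplier or symplectic with totally odd multiplier. *Automorphic* means attached to a regular algebraic, cuspidal, polarized automorphic representation of $\mathrm{GL}_n$ [BLGGT, §2.1].

Let $K/\mathbb Q_\ell$ be finite. Let $R_K$ be the universal lifting ring of the trivial residual representation of $G_K$. If $\ell=p$, take instead its semistable quotient with fixed Hodge–Tate weights [Ki]. Two representations of $G_K$ are *linked* if, after replacing $K$ by a finite extension and choosing suitable lattices, they lie on a common irreducible component of $\operatorname{Spec}(R_K\otimes\overline{\mathbb Q}_p)$. This is the usual local hypothesis of a minimal lifting theorem. It follows from the relation "connects" of [BLGGT, §§1.3–1.4]. For $\ell\ne p$, any two potentially unramified representations of the same dimension are linked.

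**Theorem A.** *Let $F$ be an imaginary CM field and $p$ any prime. Let $\rho,\rho':G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be polarized with the same multiplier. Assume:*

1. *$\rho'$ is automorphic;*
2. *$\bar\rho^{\rm ss}\cong\bar\rho'^{\,\rm ss}$;*
3. *$\rho$ and $\rho'$ are linked at every finite place;*
4. *both $\rho(\Omega)$ and $\rho'(\Omega)$ span $M_n(\overline{\mathbb Q}_p)$, where $\Omega$ is the set of $g\in G_{F(\zeta_{p^\infty})}$ for which $\rho(g)$ and $\rho'(g)$ each have $n$ distinct eigenvalues.*

*Then $\rho$ is automorphic.*

Condition 4 concerns characteristic zero only. Given 1 and 3, it holds whenever $\rho$ and $\rho'$ are strongly irreducible. To see this, let $\mathbf D$ be the derived group of the connected monodromy group of $\rho\oplus\rho'$. It acts irreducibly on each summand, and its weights on each are distinct because the Hodge–Tate weights are distinct. Products of commutators lie in $G_{F(\zeta_{p^\infty})}$ and are Zariski dense in $\mathbf D$.

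**Theorem B.** *Let $F$ be totally real or CM, and let $\rho:G_F\to \mathrm{GL}_n(\overline{\mathbb Q}_p)$ be polarized and strongly irreducible. Assume:*

1. *above $p$, it is potentially diagonalizable (for example, crystalline and ordinary) with distinct Hodge–Tate weights;*
2. *away from $p$, it is potentially unramified;*
3. *$\bar\rho^{\rm ss}$ becomes trivial over a solvable CM extension of $F$.*

*Then $\rho$ is automorphic.*

For $F=\mathbb Q$, condition 3 holds whenever $\bar\rho^{\rm ss}$ is a sum of characters.

**Theorem C.** *Let $k=2m+1\ge7$. Suppose that $k$ is prime or, more generally, that one $\ell$-adic realization of $M_k$ is strongly irreducible. Then there is a cuspidal automorphic representation $\pi_k$ of $\mathrm{GL}_m(\mathbb A_{\mathbb Q})$ with*
$$L(M_k,s)=L(\pi_k,s-m-1),$$
*with equality of local factors at every place. In particular $\Lambda_k(s)$ is entire. The $2$-adic monodromy group of $M_k(m+1)$ is the full group $\mathrm O_m$.*

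The cases $k=3,5$ are classical. We do not prove the irreducibility hypothesis for composite odd $k$, and we do not treat even $k$. We also do not remove the minimality condition 3 from Theorem A.

### 1.3. Earlier results

The minimal lifting theorems in dimension $n$ are those of [CHT], [T12], [BLGGT, Thm. 2.3.1] and, for $p=2$, [T17]. They require an irreducible residual representation with big or adequate image.

For reducible residual representations in dimension $n>2$, the best general theorem is that of Allen, Newton and Thorne [ANT], extending [T15]. It is not restricted to minimal level. It requires ordinarity, a Steinberg place, $p>3$, $p\nmid n$, pairwise distinct polarized residual constituents, and further conditions on the residual image.

More is known in dimension $2$, through Skinner–Wiles [SW], Pan [Pa], Dotto–Thorne [DT], and the preprint [O] for $p=2$ over $\mathbb Q$. Also in dimension $2$, Thorne [T26] allows any residual representation, provided that $\rho\equiv\rho'$ modulo a sufficiently high power of $p$. Theorem A needs only a congruence of semisimplifications modulo the maximal ideal.

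### 1.4. Method

We join $\rho$ to $\rho'$ by a connected analytic family. Local families exist by hypothesis. Globalizing them modulo $\varpi^N$ is an embedding problem whose kernel is a $p$-group, and we solve it over a solvable totally real extension (§3).

After adding Taylor–Wiles primes, the obstructions to improving this approximate family are killed by an element that depends neither on $N$ nor on the field. Newton's method then gives an exact family of representations of a patched Galois group (§4). A homological lemma carries automorphy along this family (§§5–6).

Using Hensel's lemma with constants independent of the field is an idea of [T26]. Lifting with bounded loss of precision goes back to [FKP], and patched Galois groups appear in [DT]. Our patching builds on [Pa] and [NT1], and on the comparison of length with codimension in [CG]. Section 7 uses Harris's tensor product trick, as in [BLGGT, Prop. 4.1.1].

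## 2. Reductions

Sections 2–6 prove Theorem A. Let $E/\mathbb Q_p$ be a sufficiently large finite extension, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$.

Automorphy is unaffected by algebraic twists, and by solvable CM base change that preserves irreducibility [BLGGT, Lemmas 2.2.1, 2.2.2]. Solvable extensions exist with finitely many prescribed completions, linearly disjoint from any given finite extension [CHT, Lemma 4.1.2]. A compact $p$-adic Lie group has open Frattini subgroup, so we can choose such extensions without changing the image of $(\rho,\rho',\epsilon)$.

We may therefore assume the following.

- The multiplier is $\mu=\epsilon^{1-n}\delta_{F/F^+}^n$.
- $F/F^+$ is unramified at all finite places, and $4\mid[F^+:\mathbb Q]$.
- $S$ is a finite set of finite places of $F^+$, all split in $F$. It contains the places above $p$ and at least one other place.
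- $\rho$, $\rho'$ and the automorphic representation $\pi'$ attached to $\rho'$ are unramified outside $S$, and $\pi'$ has Iwahori-fixed vectors above $p$.

Let $\mathcal G_n=(\mathrm{GL}_n\times\mathrm{GL}_1)\rtimes\{1,\jmath\}$ be the group of [CHT, §2.1], with its character $\nu$. The pairings extend $\rho,\rho'$ to homomorphisms $r,r':G_{F^+}\to\mathcal G_n(E)$ with $\nu\circ r=\nu\circ r'=\mu$. At a real place $v$ we have $r(c_v)=(J_v,1)\jmath$ and $r'(c_v)=(J'_v,1)\jmath$, where $J_v$ and $J_v'$ are symmetric.

**Lemma 2.1.** *After enlarging $E$ and conjugating, $r$ and $r'$ take values in $\mathcal G_n(\mathcal O)$ and have the same reduction.*

*Proof.* Take a stable lattice $\mathcal L$ for $\rho$, with dual lattice $\mathcal L^*$. After a ramified quadratic extension, $\mathcal L$ has a basis $(e_i)$ such that $(\varpi^{2a_i}e_i)$ is a basis of $\mathcal L^*$. The midpoint lattice
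$$\sum_a(\varpi^a\mathcal L\cap\varpi^{-a}\mathcal L^*)=\bigoplus_i\varpi^{a_i}\mathcal Oe_i$$
is stable. Its formation is symmetric in the two lattices and commutes with duality, so it is self-dual.

In its reduction over $\overline{\mathbb F}$, choose a maximal chain $0\subset W_1\subset\dots\subset W_e$ of stable totally isotropic subspaces. Complete the chain with the $W_i^\perp$. Lift an adapted basis, and give its vectors the degrees $-e,\dots,e$ determined by this filtration. Multiply the vectors of degree $i$ by $\varpi^{i/(2e+1)}$. The new lattice is stable and self-dual, and its reduction is the associated graded space.

This space is the orthogonal sum of a hyperbolic semisimple module and $W_e^\perp/W_e$. The latter has no nonzero stable isotropic subspace, so it is an orthogonal sum of irreducibles. By Schur's lemma, the pairing on an irreducible is unique up to isometry. No irreducible occurs twice, because $U\perp U$ contains the isotropic subspace $\{(u,\sqrt{-1}\,u)\}$.

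Thus $W_e^\perp/W_e$ is the sum of the conjugate self-dual constituents of odd multiplicity. The whole reduction, with its pairing, is therefore determined by $\bar\rho^{\rm ss}$. The same applies to $\rho'$. ∎

We use the following fact from rigid geometry.

**(R)** Let $Y$ be a connected normal rigid space that is an increasing admissible union of affinoids. If a function $f$ is nonzero at two given points, then these points lie in a connected affinoid open on which $f$ is invertible.

Indeed, $\{f\ne0\}$ is connected [Co, §2], and it is again an increasing admissible union of affinoids. We write $\mathcal O^\circ(Y)$ for the ring of power-bounded functions.

**Lemma 2.2.** *After a further solvable base change, the following exist.*

1. *A complete Noetherian local $\mathcal O$-algebra $(A_0,\mathfrak m_0)$ with residue field $\mathbb F$.*
2. *A connected normal affinoid $Y$, points $x,x'\in Y(E)$, and a map $A_0\to\mathcal O^\circ(Y)$ sending $\mathfrak m_0$ into $\varpi\mathcal O^\circ(Y)$, such that $(x,x'):A_0\to\mathcal O\times_{\mathbb F}\mathcal O$ is surjective.*
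3. *For $v\in S$ and for $v\mid\infty$, homomorphisms $r_v:G_{F_v^+}\to\mathcal G_n(A_0)$ with multiplier $\mu$, specializing to $r$ at $x$ and to $r'$ at $x'$. For $v\mid p$, the pushforward of $r_v$ to any finite $E$-algebra is semistable.*

*Proof.* Let $v\in S$. Normalize the component that links $\rho$ and $\rho'$ at $v$. Its rigid generic fibre is connected [Co, Thm. 2.3.1]. By (R), we obtain a family of representations of $G_{K_v}$, for some finite $K_v/F_v^+$, over a connected normal affinoid. Two of its fibres are conjugate to the given matrix representations.

Take the product with a connected affinoid in $\mathrm{GL}_n$ containing the two conjugating matrices, and conjugate the family. We obtain a family over a connected normal affinoid $Y_v$ whose fibres at two $E$-points are exactly the given representations.

After enlarging $K_v$, this family takes values in $1+\varpi M_n(\mathcal O^\circ(Y_v))$. It is then classified by a map $R_{K_v}\to\mathcal O^\circ(Y_v)$. For $v\mid p$ we use here that $Y_v$ is reduced and that all fibres are semistable with the same weights.

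Let $\mathbb D$ be the closed unit disc with coordinate $\xi$. Put
$$A_0=\Big(\widehat\bigotimes_{v\in S}R_{K_v}\Big)[[t]],\qquad Y=\prod_{v\in S}Y_v\times\mathbb D,\qquad t\mapsto\varpi\xi,$$
and set $\xi(x)=1$ and $\xi(x')=0$. At a real place put
$$r_v(c_v)=\big(J'_v+t\,\varpi^{-1}(J_v-J_v'),\,1\big)\jmath .$$
This is an involution because the matrix is symmetric.

Finally, make a base change whose completions contain the Galois closures of the $K_v$. The new decomposition groups are conjugates of subgroups of the old ones. The conjugating elements $(r(g),r'(g))$ lift to $\mathcal G_n(A_0)$, so the families can be transported to them. ∎

## 3. Embedding problems

Let $G$ be a profinite group with homomorphisms $G_w\to G$ indexed by a finite set $T$, and let $W$ be a discrete $G$-module. Write $H^2_T(G,W)$ for the second cohomology of
$$\operatorname{Cone}\Big(C^\bullet(G,W)\to\bigoplus_{w\in T}C^\bullet(G_w,W)\Big)[-1].$$
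An extension of $G$ by $W$, with splittings over the $G_w$, has a class in this group. The class vanishes exactly when some global splitting restricts to $W$-conjugates of the given ones.

Let $K$ be a number field and $T$ a finite set of places containing those above $p$ and $\infty$. Let $Q$ be a finite set of places disjoint from $T$. Let $W$ be a finite $p$-primary $G_{K,T}$-module, with Cartier dual $W^*$. Poitou–Tate duality [Mi, I.4, II.3] gives a perfect pairing between
$$\mathrm{Ob}_Q(W)=\ker\Big(H^2_T(G_{K,T\cup Q},W)\to\bigoplus_{w\in Q}H^2(K_w,W)\Big)$$
and
$$\mathrm{Sel}_Q(W^*)=\ker\Big(H^1(G_{K,T},W^*)\to\bigoplus_{w\in Q}H^1(K_w,W^*)\Big).\tag{3.1}$$
Indeed, $H^2_{T\cup Q}(G_{K,T\cup Q},W)$ is dual to $H^1(G_{K,T\cup Q},W^*)$, and $\mathrm{Ob}_Q(W)$ is its quotient by the image of $\bigoplus_{w\in Q}H^1(K_w,W)$. Under this duality, restriction is adjoint to corestriction.

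**Proposition 3.1.** *Let $K$ be totally real. Let $\gamma:G_{K,T}\to\Gamma$ be a surjection onto a compact $p$-adic Lie group, through which $\epsilon$ factors. Let $\Phi\to\Gamma$ be a surjection whose kernel is a finite $p$-group. For $v\in T$, let $\alpha_v:G_{K_v}\to\Phi$ be a lift of $\gamma$.*

*Then there is a tower of cyclic extensions $K'/K$, in which $T$ splits completely, and a surjective lift $\alpha:G_{K',T}\to\Phi$ of $\gamma$ whose restriction at each place above $v\in T$ is $\Phi$-conjugate to $\alpha_v$.*

*Proof.* For each element of the finite Frattini quotient of $\Phi$, Chebotarev's theorem gives a place outside $T$ with an unramified local lift sending Frobenius to that element. Choose these places distinct, and add them, with their lifts, to $T$.

No proper subgroup of a finite group meets every conjugacy class. Hence, over any $T$-split extension, $\gamma$ remains surjective and every solution $\alpha$ is surjective. Every solution is also unramified at the added places.

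Filter $\ker(\Phi\to\Gamma)$ by its lower $p$-central series. By induction it suffices to lift through one graded piece $W$, which is an $\mathbb F_p[\Gamma]$-module. Let $K$ now denote the current field. Conjugate the local lifts so that they lift the current solution. The obstruction is then a class $o\in\mathrm{Ob}_\emptyset(W)$. Unramified local problems are solvable, so the inflation of $o$ lies in $\mathrm{Ob}_Q(W)$ for every $Q$.

Choose a $T$-split cyclic extension $K_1/K$ of degree $p$. Choose $Q$ containing its ramified places. By Chebotarev, we can take $Q$ so large that every class in $\mathrm{Sel}_Q(W^*)$ over $K_1$ is inflated from
$$\operatorname{Gal}(K_1(W^*)/K_1)=\operatorname{Gal}(K(W^*)/K).$$
Such a class is a restriction from $K$. Its corestriction is therefore a multiple of $p$, hence zero. By duality, $o$ dies over $K_1$.

We obtain a solution over $K_1$ that is unramified outside $T\cup Q$ and has finite inertia image at $Q$. A further solvable $T$-split extension removes this ramification. All the fields are totally real, because the real places split. ∎

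## 4. A family through $\rho$ and $\rho'$

### 4.1. The constants

Let $I_0=\ker(x,x')\subset A_0$. Let $\Gamma$ be the image of
$$(r,r',\epsilon):G_{F^+}\to\mathcal G_n(A_0/I_0)\times\mathbb Z_p^\times .$$
Let $\Phi$ be the group of pairs $(g,a)\in\mathcal G_n(A_0)\times\mathbb Z_p^\times$ that map into $\Gamma$ and satisfy $\nu(g)\in\mathcal O^\times$. It is an extension of $\Gamma$ by $1+M_n(I_0)$. We write $\epsilon$ for its second projection. A superscript $0$ denotes the index two subgroup corresponding to the CM field. Each element of $\Phi^0$ has a matrix in $\mathrm{GL}_n(A_0)$.

Choose $g_1,\dots,g_s\in\Phi^0$ lifting elements of $\Omega$, such that their matrices span at both $x$ and $x'$. Then $\epsilon(g_i)=1$. The annihilator of $M_n(A_0)/\sum A_0g_i$ lies in neither $\ker x$ nor $\ker x'$. By prime avoidance there is $f_1\in A_0$, nonzero at both points, with
$$f_1M_n(A_0)\subset\sum_iA_0g_i.\tag{4.1}$$

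There is also $z\in\Phi^0$ with scalar matrix and $\epsilon(z)\ne1$. Otherwise $\epsilon|_{G_F}$ would factor through the image of $G_F$ in $\mathrm{PGL}_n(E)^2$. Its differential would be a nonzero invariant linear form on a $\mathbb Q_p[G_F]$-submodule of $\operatorname{ad}^0\rho\oplus\operatorname{ad}^0\rho'$. This is impossible, because that module is semisimple and has no invariants.

Put
$$f=2\,(\epsilon(z)-1)\,f_1\prod_i\operatorname{disc}(g_i),$$
where $\operatorname{disc}$ is the discriminant of the characteristic polynomial. By (R), choose a connected affinoid $Y'\subset Y$ containing $x$ and $x'$ on which $f$ is invertible.

The ring $A=\mathcal O^\circ(Y')$ is a $\varpi$-adically complete domain, and $A[1/p]$ is Noetherian. Let $I=\ker(x,x')\subset A$. Fix $b\geq1$ with $\varpi^b\in fA$, and put
$$j=2b+1,\qquad N=4b+1.$$
It is essential that these constants are fixed before the next field is chosen.

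### 4.2. An approximate family

Apply Proposition 3.1 to $\Phi_N=\Phi/(1+M_n(\mathfrak m_0^NI_0))$ and the local lifts $(r_v,\epsilon)$. We obtain a totally real field $L^+$ and a surjection
$$\alpha:G_{L^+,T}\to\Phi_N,$$
where $T$ is now the set of places of $L^+$ above $S$ and $\infty$. For $w\in T$, the restriction of $\alpha$ to $G_w=G_{L^+_w}$ lifts to a $\Phi$-conjugate $r_w$ of one of the families $r_v$.

Put $L=L^+F$. The assumptions of §2 hold over $L$, and the image of $(\rho,\rho',\epsilon)$ is unchanged. It suffices to prove that $\rho|_{G_L}$ is automorphic.

### 4.3. Taylor–Wiles primes

For an $A_0/\mathfrak m_0^N$-module $\mathcal N$, let $W(\mathcal N)=M_n(\mathcal N)$, with the adjoint action through $\alpha$. If $\mathcal N$ is finite, the trace pairing identifies $W(\mathcal N)^*$ with $M_n(\mathcal N^\vee)(1)$.

These modules have bounded exponent and split over one number field. So there is a single finite quotient of $G_{L^+,T}$ through which all the $W(\mathcal N)^*$ and all their $1$-cocycles factor. Choose $\phi_1,\dots,\phi_q\in\alpha^{-1}\{g_1,\dots,g_s\}$ representing the whole image of this set in that quotient.

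**Lemma 4.1.** *Let $\mathcal N$ be finite and $W=W(\mathcal N)$. Let $\kappa\in Z^1(G_{L^+,T},W^*)$ satisfy $\kappa(\phi_l)\in(\phi_l-1)W^*$ for all $l$. Then $f$ kills the class of $\kappa$.*

*Proof.* By the choice of the $\phi_l$, we have $\kappa(g)\in(g_i-1)W^*$ whenever $\alpha(g)=g_i$. For $h\in\ker\alpha$ we have $\kappa(hg)=\kappa(h)+\kappa(g)$. Hence $\kappa(h)\in(g_i-1)W^*$ for all $i$.

Since $\epsilon(g_i)=1$, this gives $\operatorname{tr}(g_i\kappa(h))=0$ for all $i$. By (4.1), $f_1\kappa(h)=0$. So $f_1\kappa$ is inflated from $\Phi_N$.

The element $z$ is central in $\Phi_N^0$ and acts on $W^*$ by $\epsilon(z)$. Hence $\epsilon(z)-1$ kills $H^1(\Phi_N^0,W^*)$, and $2(\epsilon(z)-1)$ kills $H^1(\Phi_N,W^*)$. ∎

For $M\ge1$ choose a set $Q_M=\{w_{1,M},\dots,w_{q,M}\}$ of distinct places of $L^+$, outside $T$ and split in $L$, such that the Frobenius at $w_{l,M}$ tends to $\phi_l$ as $M\to\infty$. The norms $\mathrm Nw_{l,M}$ then tend to $1$ in $\mathbb Z_p$. By Lemma 4.1 and the duality (3.1), for all large $M$,
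$$f\cdot\mathrm{Ob}_{Q_M}(W(\mathcal N))=0\quad\text{for every finite }\mathcal N.\tag{4.2}$$

### 4.4. The patched Galois group

Let $L_1/L^+$ be the extension cut out by $\bar r$ and $\bar\epsilon$. Let $\Pi_M$ be the Galois group over $L^+$ of the maximal pro-$p$ extension of $L_1$ unramified outside $T\cup Q_M$. Define $\Pi_0$ in the same way, with $Q_0=\emptyset$.

The group $\Pi_0$ is finitely generated, and $\alpha$ factors through it. The kernel of $\Pi_M\to\Pi_0$ is pro-$p$ and is normally generated by $q$ tame inertia generators. By the Frattini argument, these elements and any lifts of generators of $\Pi_0$ generate $\Pi_M$.

We can therefore choose a free profinite group $\Psi$ of finite rank, and surjections $\Psi\to\Pi_M$, with the following properties.

- The composite $\Psi\to\Pi_0$ is independent of $M$.
- Fixed generators $\sigma_1,\dots,\sigma_q$ map to generators of tame inertia at the $w_{l,M}$.
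- For each $w\in T$, fixed generators of $\Psi$ map to the images of a fixed finite generating set of $G_w$.

Choose $\phi_{l,M}\in\Psi$ lifting the Frobenius at $w_{l,M}$. Pass to a subsequence along which each $\phi_{l,M}$ converges, and denote the limit again by $\phi_l$.

Let $K_M=\ker(\Psi\to\Pi_M)$. By a diagonal argument, we may assume that $K_MU$ is eventually constant for each open normal $U\subset\Psi$. Let $K_\infty$ be the intersection of these eventual values, and put $\Pi_\infty=\Psi/K_\infty$. Then the following holds.

**(L)** A continuous homomorphism from $\Psi$ to a finite group factors through $\Pi_\infty$ if it factors through infinitely many $\Pi_M$. If it factors through $\Pi_\infty$, it factors through $\Pi_M$ for all large $M$.

By (L), we have homomorphisms $G_w\to\Pi_\infty$ for $w\in T$. In $\Pi_\infty$, the element $\sigma_l$ generates a pro-$p$ group and commutes with $\phi_l$. The quotient of $\Pi_\infty$ by the closed normal subgroup generated by the $\sigma_l$ is $\Pi_0$.

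**Lemma 4.2.** *Let $\mathcal N$ be any $A_0/\mathfrak m_0^N$-module. Let $o\in H_T^2(\Pi_\infty,W(\mathcal N))$ be the class of an extension in which each pair $\phi_l,\sigma_l$ has commuting lifts. Then $fo=0$.*

*Proof.* Since $\mathcal N$ is a union of finite modules, we may assume that it is finite. The extension is then pulled back from a finite quotient of $\Pi_\infty$. By (L), it defines a class $o_M\in H^2_T(G_{L^+,T\cup Q_M},W(\mathcal N))$ for large $M$.

The lift of $\sigma_l$ to the finite extension group has $p$-power order. So, for large $M$, the commuting lifts satisfy the tame relation at $w_{l,M}$. Hence $o_M\in\mathrm{Ob}_{Q_M}$, and $fo_M=0$ by (4.2).

A trivialization of $fo_M$ consists of a homomorphism to a fixed finite group, together with an element of $W(\mathcal N)$ for each $w\in T$. The homomorphism factors through $\Pi_M$, because the image of $G_{L_1}$ is a $p$-group. There are only finitely many such data on $\Psi$, so one of them occurs for infinitely many $M$. By (L), it trivializes $fo$. ∎

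### 4.5. Newton's method

**Proposition 4.3.** *There is a continuous homomorphism $r_A:\Pi_\infty\to\mathcal G_n(A)$ with multiplier $\mu$, congruent to $\bar r$ modulo $\varpi$, which specializes to $r$ at $x$ and to $r'$ at $x'$. Its restriction to $G_w$ is conjugate to $r_w$ for every $w\in T$.*

*Proof.* Define a *solution of order $a$* to be a continuous homomorphism $r_a:\Pi_\infty\to\mathcal G_n(A/\varpi^aI)$ with multiplier $\mu$, together with matrices $u_w\in\mathrm{GL}_n(A/\varpi^aI)$ such that $r_a|_{G_w}=u_wr_wu_w^{-1}$.

The ideal $\mathfrak m_0^NI_0$ maps into $\varpi^NI$. So $\alpha$ gives a solution of order $N$, with all $u_w=1$.

Suppose given a solution of order $a\ge N$ that is congruent to $\alpha$ modulo $\varpi^jI$. We construct a solution of order $a+1$ that agrees with it modulo $\varpi^{a-2b}I$. Since $a-2b\ge j$, this step can be iterated. The resulting sequence converges to the required $r_A$.

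For $j\le e\le a$, the kernel of $A/\varpi^{e+j}I\to A/\varpi^eI$ has square zero. Division by $\varpi^e$ identifies it with $\mathcal N=I/\varpi^jI$. The obstruction to lifting the given solution from order $e$ to order $e+j$ is therefore a class
$$o_e\in H^2_T(\Pi_\infty,W(\mathcal N)).$$
This group is an $A$-module. By functoriality of obstructions, $o_{a-2b}=\varpi^b\,o_{a-b}$.

We check that Lemma 4.2 applies to $o_{a-b}$. Lift the matrices of $r_a(\phi_l)$ and $r_a(\sigma_l)$ to $P\in\mathrm{GL}_n(A)$ and to $1+X$ with $X\in M_n(I)$. Put $D=[P,\,\cdot\,]$. Then $DX\in\varpi^aM_n(I)$.

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $P$, and put
$$h(Z)=\prod_{i\neq i'}(Z-\lambda_i+\lambda_{i'})\in A[Z].$$
Then $Dh(D)=0$ and $h(0)=\pm\operatorname{disc}P$. The matrix $P$ is congruent to some $g_i$ modulo $\varpi^{b+1}$, and $\operatorname{disc}g_i$ divides $\varpi^b$. So $\operatorname{disc}P$ is a unit times $\operatorname{disc}g_i$, and it too divides $\varpi^b$. Consequently
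$$X'=h(0)^{-1}h(D)X$$
commutes with $P$ and lies in $X+\varpi^{a-b}M_n(I)$. The matrices $P$ and $1+X'$ are the required commuting lifts.

Thus $fo_{a-b}=0$. Since $\varpi^b\in fA$, we get $o_{a-2b}=0$. The solution therefore lifts from order $a-2b$ to order $a-2b+j=a+1$. ∎

## 5. A patching lemma

The modules of automorphic forms below may have unbounded rank, so we patch their resolutions.

Let $\Lambda=\mathcal O[[y_1,\dots,y_d]]$, with maximal ideal $\mathfrak n$. Let $R=\Lambda[[X_1,\dots,X_h]]$, with maximal ideal $\mathfrak m_R$.

**Lemma 5.1.** *For $M\geq1$, let $H_M$ be an $R$-module that is finite free over $\Lambda/\mathfrak n^M$. Let $J\subset R$ be an ideal, each of whose elements is a limit of elements $t_M\in\operatorname{Ann}H_M$. Let $\mathfrak p\supset J$ be the kernel of an $\mathcal O$-algebra map $R\to\mathcal O$. Assume:*

*(a) each $H_M$ has a quotient isomorphic to $R/(\mathfrak p,\varpi^M)$;*

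*(b) $(R/J)_{\mathfrak p}$ has embedding dimension at most $d$.*

*Then $(R/J)_{\mathfrak p}$ is regular of dimension $d$. Let $\mathfrak P\subset\mathfrak p$ be the prime of $R$ corresponding to its generic point. For every $\mathcal O$-algebra map $x:R/\mathfrak P\to\mathcal O$, no fixed power of $\varpi$ kills $H_M\otimes_{R,x}\mathcal O$ for all large $M$.*

*Proof.* Let $\mathcal K_M$ be the Koszul complex of the operators $X_i\otimes1-1\otimes X_i$ on $R\otimes_\Lambda H_M$. It is a resolution of $H_M$, of length $h$, by finite free $R/\mathfrak n^MR$-modules. Every element of $\operatorname{Ann}H_M$ acts on it null-homotopically.

Fix a nonprincipal ultrafilter $\mathfrak U$. Using ultraproducts, put
$$\mathcal K=\varprojlim_i\prod_{\mathfrak U}\mathcal K_M/\mathfrak m_R^i,\qquad H=H_0(\mathcal K),\qquad C=\operatorname{Hom}_R(\mathcal K,R).$$
An ultraproduct of free modules over a finite local ring is free. So the terms of $\mathcal K$ are completions of free $R$-modules. The terms of $C$ are then products of copies of $R$. They are flat and lie in degrees $0,\dots,h$.

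For every ideal $\mathfrak b$ we have
$$H^0(C/\mathfrak bC)=\operatorname{Hom}_R(H,R/\mathfrak b).$$
For open $\mathfrak b$ we also have $H/\mathfrak bH=\prod_{\mathfrak U}H_M/\mathfrak bH_M$. The homotopies pass to the limit, so every element of $J$ acts null-homotopically on $\mathcal K$ and on $C$.

The regular local ring $R_{\mathfrak p}$ has dimension $d+h$. By (b), there are $t_1,\dots,t_h\in J$ forming part of a regular system of parameters. Let $\mathfrak P\subset\mathfrak p$ be the prime with $\mathfrak PR_{\mathfrak p}=(t_1,\dots,t_h)$. By flatness, and because the $t_i$ are null-homotopic,
$$C_{\mathfrak p}/\mathfrak PC_{\mathfrak p}\ \simeq\ C_{\mathfrak p}\otimes\operatorname{Kos}(t_1,\dots,t_h)\ \cong\ \bigoplus_{i=0}^hC_{\mathfrak p}[i]^{\oplus\binom hi}.\tag{5.1}$$
The left side has no cohomology in negative degrees. The summand $C_{\mathfrak p}[h]$ then shows that $H^e(C_{\mathfrak p})=0$ for $e<h$.

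By (a), there is a nonzero map $H\to R/\mathfrak p$. So the bounded flat complex $C_{\mathfrak p}$ is not acyclic, and $H^h(C_{\mathfrak p})\ne0$. Taking $H^0$ in (5.1) gives
$$\operatorname{Hom}_R(H,R/\mathfrak P)\ne0 .$$

Since $J$ kills $H$, it follows that $J\subset\mathfrak P$. This proves the first assertion.

It also follows that $H$ surjects onto a nonzero ideal of the domain $R/\mathfrak P$. This ideal is finitely generated and has full support. Hence $H\otimes_{R,x}\mathcal O$ surjects onto $\mathcal O$. If $\varpi^e$ killed $H_M\otimes_{R,x}\mathcal O$ for all large $M$, it would kill $H\otimes_{R,x}\mathcal O/\varpi^{e+1}$, which is impossible. ∎

## 6. Proof of Theorem A

### 6.1. Automorphic forms

Let $\mathbf G/L^+$ be the unitary group in $n$ variables, split by $L$, that is compact at infinity and quasi-split at all finite places. The representation $\pi'_L$ descends to $\mathbf G$ [La, Thm. 5.4]. Fix its weight, and choose a level $U$ at which it occurs. We take $U$ hyperspecial outside $S$, Iwahori above $p$, and torsion-free at one other place above $S$.

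Let $U_0(Q_M)$ be obtained from $U$ by imposing Iwahori level at $Q_M$. Let $U_1(Q_M)$ be the kernel of the map from $U_0(Q_M)$ to $\Delta_M$, the maximal $p$-quotient of $\prod_{w\in Q_M}(k(w)^\times)^n$. Write $\mathcal S(\cdot)$ for $\mathcal O$-valued algebraic modular forms of the fixed weight, localized at the Hecke eigensystem of $\bar\rho$.

We use the following standard facts, which hold for all $p$. See [La, Cor. 5.3], [BLGGT, Thm. 2.1.1], [CHT, §3.3] and [NT1, §4].

- Each automorphic representation $\varsigma$ occurring in these spaces has a semisimple Galois representation $\rho_\varsigma$, unramified outside $S\cup Q_M$, with $\rho_\varsigma^c\cong\rho_\varsigma^\vee\otimes\mu$. It is semistable above $p$, with the fixed Hodge–Tate weights. It satisfies local–global compatibility up to semisimplification at split places prime to $p$.
- If $\rho_\varsigma$ is irreducible, then it is automorphic in the sense of §1.2.
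- $\mathcal S(U_1(Q_M))$ is free over $\mathcal O[\Delta_M]$, with coinvariants $\mathcal S(U_0(Q_M))$.
- The unramified Hecke algebra $\mathbb T_M$ acting on $\mathcal S(U_1(Q_M))$ is reduced and finite flat over $\mathcal O$.

Let $\mathcal P$ be the universal deformation ring of the determinant of $\bar\rho|_{\Psi^0}$, in the sense of Chenevier. It is Noetherian [Ch, §3]. The representations $\rho_\varsigma$ factor through $\Pi_M^0$, and their determinants define a surjection $\mathcal P\to\mathbb T_M$.

Put $d=nq$ and $\Lambda=\mathcal O[[y_{l,i}:1\le l\le q,\ 1\le i\le n]]$. Send $y_{l,i}$ to the $i$-th elementary symmetric function of the eigenvalues of $\sigma_l-1$, viewed in $\mathcal P$. Extend this map to a surjection $R=\Lambda[[X_1,\dots,X_h]]\to\mathcal P$.

Write $\mathcal O[\Delta_M]$ as a quotient of $\mathcal O[[Z_{l,i}]]$, where the $1+Z_{l,i}$ are the generators corresponding to $\sigma_l$. The local components $\varsigma_w$ at $w\in Q_M$ are subquotients of tamely ramified principal series. By local–global compatibility, $y_{l,i}$ therefore acts on forms as the $i$-th elementary symmetric function of $Z_{l,1},\dots,Z_{l,n}$.

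The ring $\mathcal O[[Z]]$ is finite free over $\Lambda$. After passing to a subsequence, the kernel of $\mathcal O[[Z]]\to\mathcal O[\Delta_M]$ lies in $\mathfrak n^M\mathcal O[[Z]]$. Hence
$$H_M=\mathcal S(U_1(Q_M))/\mathfrak n^M$$
is finite free over $\Lambda/\mathfrak n^M$.

Let $J_M=\ker(R\to\mathbb T_M)$. After passing to another subsequence, $J_M+\mathfrak m_R^i$ is eventually constant for each $i$. Let $J$ be the intersection of these eventual values. Each element of $J$ is a limit of elements of $J_M$. Each finite quotient of $R/J$ is a quotient of $\mathbb T_M$ for all large $M$.

The reduction of $r_A$ modulo any power of $\varpi$ has finite image and lifts $\bar r$. Its determinant therefore gives a map $R\to\mathcal P\to A$. We again write $x,x':R\to\mathcal O$ for the composites with $x$ and $x'$. They correspond to $\rho$ and $\rho'$, and they kill every $y_{l,i}$.

Put $\mathfrak p=\ker x'$. Since $\rho'$ occurs at level $U$, we have $J\subset\mathfrak p$, and hypothesis (a) of Lemma 5.1 holds.

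### 6.2. The local ring at $\rho'$

Consider deformations of $\rho'|_{\Pi_\infty^0}$ to Artin local $E$-algebras that are conjugate self-dual with multiplier $\mu$ and semistable on $G_w$ for all $w\mid p$. Let $R^{\rm def}$ be their universal deformation ring.

**Lemma 6.1.** *The ring $R^{\rm def}$ has embedding dimension at most $nq$, and it surjects onto the completion of $(R/J)_{\mathfrak p}$.*

*Proof.* A tangent vector is a class $\kappa\in H^1(\Pi_\infty,\operatorname{ad}r')$. The matrix $\kappa(\sigma_l)$ commutes with $\rho'(\phi_l)$, whose centralizer has dimension $n$.

If all the $\kappa(\sigma_l)$ vanish, then $\kappa$ comes from $\Pi_0$ and is de Rham above $p$. The local components of $\pi'_L$ are generic, so $\kappa$ lies in $H^1_f(L^+,\operatorname{ad}r')$ [NT1, §1]. Newton and Thorne prove that this group is zero, for any $p$, when $\rho'(G_{L(\zeta_{p^\infty})})$ is enormous [NT1, Thm. A]. Enormous means that every simple submodule of $M_n$ has nonzero trace pairing with an eigenprojector of some regular semisimple element. This follows from condition 4. The bound on the embedding dimension follows.

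Now let $B$ be an Artin quotient of $(R/J)_{\mathfrak p}$. Let $B^\circ$ be the image of $R$ in $B$; it is finite over $\mathcal O$. Since $\rho'$ is absolutely irreducible, the determinant over $B$ comes from a deformation $\rho_B$ of $\rho'|_{\Psi^0}$ [Ch, Thm. 2.22].

Each ring $B^\circ/\varpi^e$ is a quotient of $\mathbb T_M$ for large $M$. So the trace of $\rho_B$ is conjugate self-dual and factors through $\Pi_\infty^0$. The same then holds for $\rho_B$.

It remains to show that $\rho_B$ is semistable. Let $\mathcal E$ be the image of $R[\Psi^0]$ in $M_n(B)$. It is a lattice in $\rho_B^{\oplus n}$. Let $\mathcal E_M$ be the image of $R[\Psi^0]$ in $\prod_\varsigma\operatorname{End}(\rho_\varsigma)$, the product taken over the $\varsigma$ occurring in $\mathcal S(U_1(Q_M))$. It is a lattice in a representation that is semistable at each $w\mid p$, with Hodge–Tate weights in a fixed interval.

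Fix $e$ and take $M$ large. If $a\in R[\Psi^0]$ maps to zero in $\mathcal E_M$, then $\operatorname{tr}\rho_B(ag)\in\varpi^eB^\circ$ for all $g$. The trace form is nondegenerate, so $\rho_B(a)\in\varpi^{e-e_0}\mathcal E$, where $e_0$ depends only on $B$. Thus $\mathcal E/\varpi^{e-e_0}\mathcal E$ is a quotient of $\mathcal E_M$.

Liu's theorem [Li] says that a $p$-adic representation is semistable if all its finite reductions are quotients of lattices in semistable representations with uniformly bounded weights. So $\rho_B$ is semistable. The resulting map $R^{\rm def}\to B$ is surjective, because $B$ is generated by traces. ∎

### 6.3. Conclusion

Lemma 5.1 now applies, so $(R/J)_{\mathfrak p}$ is regular of dimension $nq$. The surjection of Lemma 6.1 is therefore an isomorphism.

By Proposition 4.3 and Lemma 2.2, the completion of $r_A$ at $x'$ is a deformation of the type classified by $R^{\rm def}$. Hence $\mathfrak P$ maps to zero in the completion of $A[1/p]$ at $x'$. Since $A[1/p]$ is a Noetherian domain, $\mathfrak P$ maps to zero in $A$. In particular $x(\mathfrak P)=0$. By Lemma 5.1,
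$$\text{no fixed power of $\varpi$ kills $H_M\otimes_{R,x}\mathcal O$ for all large $M$.}\tag{6.1}$$

Suppose that $\rho|_{G_L}$ is not one of the finitely many $\rho_\varsigma$ occurring in $\mathcal S(U)$. Choose $t\in R$ that vanishes at all of these, with $x(t)\neq0$. Let $\theta_M\in R$ lift
$$\prod_{l=1}^q\ \prod_{i\ne i'}\big(\lambda_{l,i}-\mathrm Nw_{l,M}\cdot\lambda_{l,i'}\big)\in\mathcal P,$$
where the $\lambda_{l,i}$ are the eigenvalues of $\phi_{l,M}$.

Let $\varsigma$ occur in $\mathcal S(U_0(Q_M))$. If it is unramified at $Q_M$, then $t$ kills it. Otherwise one of its components at $Q_M$ is a constituent of a reducible unramified principal series. Two Frobenius eigenvalues then have ratio $\mathrm Nw_{l,M}$, and $\theta_M$ kills it. So $t\theta_M$ kills
$$\mathcal S(U_0(Q_M))=\mathcal S(U_1(Q_M))/(Z).$$

A fixed power $(Z)^e$ lies in $(y)\mathcal O[[Z]]$. Hence $x(t\theta_M)^e$ kills $H_M\otimes_{R,x}\mathcal O$. But
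$$x(t\theta_M)\longrightarrow\pm\,x(t)\prod_l\operatorname{disc}\rho(\phi_l)\neq0,$$
which contradicts (6.1).

So $\rho|_{G_L}\cong\rho_\varsigma$ for some $\varsigma$. It is irreducible, hence automorphic. Solvable descent proves Theorem A. ∎

## 7. Proof of Theorem B

We may assume that $n\ge2$.

**Lemma 7.1.** *There are non-CM newforms $\mathsf f$ of arbitrarily large weight that are ordinary of level prime to $p$, potentially unramified away from $p$, and satisfy $\bar\rho_{\mathsf f}^{\rm ss}=1\oplus\bar\epsilon^{-1}$.*

*Proof.* Choose a prime $\ell\equiv1\pmod{12p}$. By Mazur [Ma, II.9.7], there is a mod $p$ cusp form of weight $2$ and level $\Gamma_0(\ell)$ on which $T_u$ acts as $1+u$ for every prime $u\ne\ell$. Let $w>2$ satisfy $w\equiv 2\pmod{12(p-1)}$. Multiplying by $E_{w-2}\equiv1\pmod p$ gives such a form in weight $w$.

Let $\chi$ be a Dirichlet character modulo $\ell$ of order $p$. The corresponding cover of $X_0(\ell)$ is étale over $\mathbb Z[1/\ell]$ [Ma, II.2]. So cusp forms of weight $w$ with characters $1$ and $\chi$ are sections of two line bundles on $X_0(\ell)_{\mathcal O}$ that have the same reduction. Both bundles have vanishing $H^1$, so the two spaces of forms have the same reduction. This is Carayol's argument.

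The Deligne–Serre lemma now lifts our eigenvalues to an eigenform $\mathsf f$ of level $\ell$ and character $\chi$. It is ordinary because $a_p\equiv1$. It is new and principal series at $\ell$ because $\chi$ has conductor $\ell$. It has no complex multiplication, because no imaginary quadratic field is ramified only at a prime $\ell\equiv1\pmod4$. ∎

Choose $\mathsf f$ with $w-1$ larger than all differences of Hodge–Tate weights of $\rho$. Put $\sigma=\operatorname{Sym}^{n-1}\rho_{\mathsf f}$. It is strongly irreducible, and it is automorphic by Newton and Thorne [NT2].

After a solvable base change we may assume that $F$ is imaginary CM, that the places above $p$ split in $F/F^+$, and that $\bar\rho^{\rm ss}$ and $\bar\sigma^{\rm ss}$ are trivial. We may also assume that, at each $v\mid p$, the representations $\rho$ and $\sigma$ connect to sums of crystalline characters $\bigoplus_i\chi_{v,i}$ and $\bigoplus_i\eta_{v,i}$. Number these characters so that, for one embedding of $F_v$, their Hodge–Tate weights increase with $i$. Write $\mu_\rho$ and $\mu_\sigma$ for the multipliers.

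Let $F_1/F$ be a finite Galois extension over which $\rho\oplus\sigma$ has connected monodromy. Choose a cyclic CM extension $F'/F$ of degree $n$, split above $p$ and linearly disjoint from $F_1(\zeta_{p^\infty})$. Choose one place $v$ from each conjugate pair above $p$. Number the places $v_1,\dots,v_n$ of $F'$ above it cyclically, using a generator of $\operatorname{Gal}(F'/F)$.

By [BLGGT, Lemma A.2.5], there are algebraic characters $\theta,\theta'$ of $G_{F'}$ such that:

- $\theta\theta^c=\mu_\sigma$, and $\theta$ has at $v_i$ the Hodge–Tate weights of $\eta_{v,i}$;
- $\theta'\theta'^c=\mu_\rho$, and $\theta'$ has at $v_i$ the Hodge–Tate weights of $\chi_{v,i}$.

The multipliers are residually trivial on $G_F$. Dividing by Teichmüller lifts, we may therefore assume that $\bar\theta=\bar\theta'=1$. Put
$$\tau=\rho\otimes\operatorname{Ind}_{F'}^F\theta,\qquad\tau'=\sigma\otimes\operatorname{Ind}_{F'}^F\theta'.$$
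These representations are polarized with the same multiplier. They have the same residual semisimplification, and the same distinct Hodge–Tate weights. Both are potentially unramified away from $p$. Above $p$, both potentially connect to $\bigoplus_{i,i'}\chi_{v,i}\eta_{v,i'}$, so they are linked [BLGGT, §1.4].

We check condition 4 of Theorem A. Let $\mathbf H$ be the Zariski closure of the image of $G_{F_1(\zeta_{p^\infty})}$ under $(\rho\oplus\sigma,\operatorname{Ind}\theta,\operatorname{Ind}\theta')$. It surjects onto $\operatorname{Gal}(F'/F)$. It contains $\mathbf D\times1\times1$, where $\mathbf D$ is the derived connected monodromy group of $\rho\oplus\sigma$. The group $\mathbf D$ acts on each of $\rho$ and $\sigma$ irreducibly and with distinct weights.

Let $s\in\operatorname{Gal}(F'/F)$ have order $e$. For an orbit $O$ of $s$ on the $n$ conjugates of $\theta$, let $\theta_O$ be the product over $O$. If $O\ne O'$, our numbering shows that $\theta_O/\theta_{O'}$ has a nonzero Hodge–Tate weight. This character is inverted by $c$, so it still has infinite order over the cyclotomic tower.

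Consider a component of $\mathbf H$ above $s$. There, the eigenvalues of $\operatorname{Ind}\theta$ are the $e$-th roots of numbers $u_O$, and translation by $\mathbf H^0$ multiplies $u_O$ by $\theta_O$. So these eigenvalues are generically distinct. Multiplying by a general element of $\mathbf D$ then makes the eigenvalues of $\tau$ distinct. The same holds for $\tau'$.

Hence the elements that are regular semisimple for both $\tau$ and $\tau'$ are dense in every component of $\mathbf H$. The case $s=1$ shows that $\mathbf H$ acts irreducibly on $\operatorname{Ind}\theta$ and $\operatorname{Ind}\theta'$, and so on $\tau$ and $\tau'$. Condition 4 follows.

The representation $\tau'$ is automorphic by cyclic base change and automorphic induction [AC]. By Theorem A, so is $\tau=\operatorname{Ind}(\rho|_{G_{F'}}\otimes\theta)$. Then $\rho|_{G_{F'}}\otimes\theta$ is automorphic by [BLGGT, Lemma 2.2.4]. Untwisting and descending proves Theorem B. ∎

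## 8. Proof of Theorem C

In this section $p$ denotes a varying prime. Let $k=2m+1$, and let $V_{k,\ell}$ be the semisimplified $\overline{\mathbb Q}_\ell$-realization of $M_k$. We use the following known facts.

**(K1)** The $V_{k,\ell}$ form a compatible system of dimension $m$, with rational coefficients, pure of weight $k+1$. They are orthogonal with multiplier $\epsilon^{-k-1}$, and have Hodge–Tate weights $2,4,\dots,k-1$. The system is strictly compatible, including at $p=\ell$. See [FSY, Thm. 1.8 and §5.3] and [PT, Cor. 2.2].

**(K2)** The system is unramified at $p=2$ and at all $p>k$. At these primes,
$$(1-X)\det(1-X\operatorname{Frob}_p)=Z_k(p;X):=\exp\sum_{e\ge1}\mathsf m_k(p^e)\frac{X^e}e .$$
At an odd prime $p\ne\ell$, inertia acts through a group of order at most $2$. If $k/3<p\le k$, it acts through a reflection. See [FSY, Thm. 5.8].

**(K3)** The $2$-adic Newton slopes of $Z_k(2;X)$ are $0,2,\dots,k-1$ (Haessig [Ha]).

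**Lemma 8.1.** *For odd $k$, the representation $V_{k,2}$ is crystalline and ordinary at $2$, and its semisimplified reduction is trivial.*

*Proof.* By (K1)–(K3), it is crystalline and its Newton and Hodge polygons coincide. So it is ordinary.

Let $p>k$, and reduce modulo a prime above $2$. Pairing $x$ with $a/x$ in the Kloosterman sum gives
$$\alpha_a+\beta_a\equiv\sum_{x^2=a}\psi(2x),\qquad\alpha_a\beta_a\equiv1 .$$
Let $a$ be a closed point of $\mathbb G_m/\mathbb F_p$ of degree $e$. If $a=t^2$ in its residue field, the eigenvalues of $\operatorname{Sym}^k$ are congruent to $\psi(\pm2it)$ for $i=1,3,\dots,k$.

Otherwise $\alpha_a\equiv\beta_a\equiv1$, and the Euler factor at $a$ is
$$(1-X^e)^{-k-1}\equiv(1-X^{2e})^{-m-1}.$$
In this case the point $t$ above $a$ has degree $2e$ and trace zero.

Comparing Euler products in the two cases gives
$$Z_k(p;X)\equiv\prod_{i=1,3,\dots,k}L(\mathbb G_m,\psi(2it),X)=(1-X)^{m+1}.$$
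The Chebotarev and Brauer–Nesbitt theorems finish the proof. ∎

**Lemma 8.2.** *If $k=\ell\ge7$ is prime, then $V_{\ell,\ell}$ is strongly irreducible.*

*Proof.* We have $\mathsf m_1(p)=-1$. Hence, modulo $\ell$,
$$\mathsf m_\ell(p)-p\,\mathsf m_{\ell-2}(p)=\sum_a(\alpha_a^\ell+\beta_a^\ell)\equiv \mathsf m_1(p)^\ell=-1 .$$
For $p>k$, the trace of $\operatorname{Frob}_p$ on $V_{k,\ell}$ is $-\mathsf m_k(p)-1$. Since $m<\ell$, traces determine the semisimplified reduction. So the two representations
$$V_{\ell,\ell}\qquad\text{and}\qquad(V_{\ell-2,\ell}\oplus1)\otimes\epsilon^{-1}$$
have the same semisimplified reduction.

The second is crystalline at $\ell$, with the odd weights $1,3,\dots,\ell-2$. The first has the even weights $2,4,\dots,\ell-1$. All these weights lie in the Fontaine–Laffaille interval $[1,\ell-1]$. In this range, over an unramified extension $K/\mathbb Q_\ell$, every residual constituent of a crystalline representation has well-defined weights, and they occur among its Hodge–Tate weights [FL].

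It follows that $V_{\ell,\ell}|_{G_K}$ has no nonzero crystalline subquotient. By strict compatibility, its Weil–Deligne representation has zero monodromy operator, and inertia acts on it by a reflection. So at most one of its Jordan–Hölder factors is non-crystalline. Thus $V_{\ell,\ell}|_{G_K}$ is irreducible for every finite unramified $K/\mathbb Q_\ell$.

Suppose that it becomes reducible on an open subgroup. Its Hodge–Tate weights are distinct, so by Clifford theory it is induced from a proper extension of $\mathbb Q_\ell$. By the previous paragraph, this extension is totally ramified. The inertia invariants of the Weil–Deligne representation then have dimension at most $m/2$. But they have dimension $m-1$, and $m\geq3$. This is a contradiction. ∎

*Proof of Theorem C.* Put $V_\ell=V_{k,\ell}(m+1)$, and let $\mathbf G_\ell\subset\mathrm O_m$ be its monodromy group. By Lemma 8.2 or by hypothesis, there is a prime $\ell_0$ for which $\mathbf G_{\ell_0}^0$ acts irreducibly. The interval $(k/3,k]$ contains at least two odd primes. So, by (K2), every $\mathbf G_\ell$ contains a reflection.

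We first show that $\mathbf G_{\ell_0}=\mathrm O_m$. Let $e$ span the $(-1)$-eigenspace of a reflection in this group. Under the reflection, the Lie algebra $\mathfrak g\subset\wedge^2V_{\ell_0}$ splits as $\mathfrak g^+\oplus(e\wedge U)$, with $U\subset e^\perp$. The algebra $\mathfrak g^+$ kills $e$ and preserves $U$. So $\langle e\rangle+U$ is $\mathfrak g$-stable, and irreducibility gives $U=e^\perp$. Since $e\wedge e^\perp$ generates $\mathfrak{so}_m$, the claim follows.

By theorems of Serre, the rank and the component group of $\mathbf G_\ell$ are independent of $\ell$ [LP, §6]. So $\mathbf G_2^0$ is a connected reductive subgroup of maximal rank in $\mathrm{SO}_m$, and $\mathbf G_2$ is generated by it and one reflection. Such a subgroup is a product of groups $\mathrm{GL}(U_i)$, acting on $U_i\oplus U_i^\vee$, and groups $\mathrm{SO}(U'_j)$ with $\dim U'_j\ne2$.

The summands $U_i$, $U_i^\vee$ and $U'_j$ are irreducible and pairwise non-isomorphic. The reflection therefore preserves all of them, except that it may exchange two lines. It cannot preserve a $U_i$. Otherwise $\det U_i$ would be an algebraic character of $G_{\mathbb Q}$ of weight zero and infinite order, and no such character exists.

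Thus $V_2$ is a direct sum of orthogonal strongly irreducible representations $U'_j$ of $G_{\mathbb Q}$, and at most one plane induced from an algebraic Hecke character.

By Lemma 8.1 and (K1)–(K2), Theorem B applies to each $U'_j$. Hence every summand of $V_2$ is automorphic and has an $\ell_0$-adic companion. The sum of these companions is $V_{\ell_0}$, which is irreducible. So there is only one summand. Since $m\ge3$, we conclude that $\mathbf G_2=\mathrm O_m$ and that $V_2$ comes from a cuspidal representation $\pi_k$, which we normalize to be unitary.

Local–global compatibility [BLGGT, Thm. 2.1.1] identifies the local factors at all finite places. The Hodge–Tate weights determine the factor at infinity, except for a choice between $\Gamma_{\mathbb R}(s)$ and $\Gamma_{\mathbb R}(s+1)$ when $m$ is odd. The quotient of these two functions is not invariant, up to a constant, under $s\mapsto1-s$. Comparing the functional equation of $\pi_k$ with that of [FSY] therefore shows that the factors at infinity agree.

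Finally, $\Lambda_k(s)$ is entire by the theorem of Godement and Jacquet. ∎
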